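\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}

\begin{document}

\title[Path degeneracy and prescribed lengths]{Path degeneracy, prescribed lengths, and the Erd\H{o}s--Gy\'arf\'as conjecture for large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every graph with minimum degree at least $3$ and sufficiently large girth has a cycle whose length is a power of two. This is the large girth case of a conjecture of Erd\H{o}s and Gy\'arf\'as. In fact, if the girth is $g$, then for some $n\ge 2^{g/2-4}$ all even cycle lengths between $\log^c n$ and $n/\log^c n$ occur, where $c$ is an absolute constant. The result extends to subdivisions with prescribed path lengths, under an optimal degree condition, and to graphs that are not $p$-path degenerate. As an application, large girth forces path degeneracy in classes defined by forbidding a sparse set of cycle lengths, some of which have super-exponential expansion.
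\end{abstract}
\maketitle

\section{Introduction}

Path degeneracy goes back to \cite{NO}, and we use the version studied by Lin and Ossona de Mendez \cite{LO}. For $p\ge2$, a \emph{$p$-reduction} removes either a vertex of degree at most one, or the interior of a path with $p$ edges whose interior vertices have degree two. A graph is \emph{$p$-path degenerate} if $p$-reductions can remove all its vertices. Thus a graph fails to be $2$-path degenerate exactly when it has a subgraph with minimum degree at least $3$.

Lin and Ossona de Mendez proved that large girth forces $p$-path degeneracy in classes with sub-exponential expansion, and that girth $O(p\log p)$ suffices when the expansion is polynomial. Behind these results is a principle of Thomassen \cite{Tho}: graphs with minimum degree $3$ and large girth behave like graphs with large minimum degree. For minors, the principle is well understood \cite{DR,KO}. Minors, however, do not record lengths. We show that the principle still holds when the exact lengths of cycles and paths are prescribed.

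We write $|G|$ and $\|G\|$ for the numbers of vertices and edges of a graph $G$. Graphs are finite and simple, and logarithms are in base $2$.

\subsection{Our results}

Given a graph $F$ and positive integers $\ell=(\ell_e)_{e\in E(F)}$, let $F(\ell)$ be the subdivision of $F$ in which each edge $e$ becomes a path with $\ell_e$ edges.

Mader \cite{Mad} proved that minimum degree $\max(3,\Delta(F))$ and large girth force some subdivision of $F$. We show that the same hypotheses allow us to choose every length.

\begin{restatable}{theorem}{ThmDeg}\label{th:deg}
There is an absolute constant $c$ such that, for every graph $F$, there is an integer $g_F$ with the following property. Let $G$ have minimum degree at least $\max(3,\Delta(F))$ and girth $g\ge g_F$. Then, for some $n\ge2^{g/2-4}$, the graph $G$ contains $F(\ell)$ whenever all the $\ell_e$ are even and lie in $[\log^c n,\ n/\log^c n]$.
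\end{restatable}

The degree condition cannot be lowered, as regular graphs show, and bipartite graphs show that a parity condition is needed. In particular, minimum degree $d\ge3$ and large girth force a subdivision of $K_{d+1}$ whose paths all have the same length. Liu and Montgomery \cite{LM} obtained such subdivisions in graphs of sufficiently large average degree.

Next, we turn to graphs that are not $p$-path degenerate.

\begin{restatable}{theorem}{ThmPD}\label{th:pd}
There are absolute constants $c\ge2$ and $C$ with the following property. Let $p\ge2$ and $k\ge1$, and let $G$ be a graph with girth $g\ge Cp\log(pk)$ that is not $p$-path degenerate. Then there are integers $q\in[1,p-1]$ and $n\ge 2^{g/(2p-2)-4}$ such that $\Lambda=(pk\log n)^c$ satisfies $\Lambda^3\le n$ and the following holds.

For every graph $F$ with $|F|\le k$ and $\Delta(F)\le3$, the graph $G$ contains $F(\ell)$ whenever all the $\ell_e$ are multiples of $2q$ in $[\Lambda,n/\Lambda]$.
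\end{restatable}

The modulus is best possible: consider a bipartite cubic graph with each edge replaced by a path with $q$ edges.

\subsection{Applications}

\subsubsection*{Powers of two}
The following problem is known as the Erd\H{o}s--Gy\'arf\'as conjecture.

\begin{conjecture}[\cite{Erd}]\label{conj:EG}
Every graph with minimum degree at least $3$ has a cycle whose length is a power of two.
\end{conjecture}

It is known for some restricted classes, such as $3$-connected cubic planar graphs \cite{HK}. The closest earlier work is that of Liu and Montgomery \cite{LM}. They proved that a graph of sufficiently large average degree has cycles of all even lengths in $[\log^8 t,t]$ for some large $t$, and hence one whose length is a power of two.

For minimum degree $3$, much less was known. There are two cycles whose lengths differ by one or two \cite{BV}, and large girth forces cycles of all even lengths modulo a fixed integer \cite{Tho}. In expanders, cycle lengths can be prescribed up to a bounded error \cite{FK}. We prove the conjecture whenever the girth exceeds an absolute constant.

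\begin{restatable}{theorem}{ThmEG}\label{th:EG}
There are absolute constants $c$ and $g_0$ with the following property. Let $G$ have minimum degree at least $3$ and girth $g\ge g_0$. Then, for some $n\ge2^{g/2-4}$, the graph $G$ has cycles of all even lengths in $[\log^c n,\ n/\log^c n]$. In particular, $G$ has a cycle whose length is a power of two.
\end{restatable}

Our value of $g_0$ is large, and we do not settle Conjecture~\ref{conj:EG} for smaller girth.

Theorem~\ref{th:EG} gives $2^{g/2}/g^{O(1)}$ consecutive even cycle lengths, which is the Moore bound up to a polynomial in $g$. An exponential improvement would refute the conjecture on cages discussed in \cite{LO}. Sudakov and Verstra\"ete \cite{SV} obtained exponentially many consecutive even lengths when the average degree is a large constant.

\subsubsection*{Classes with forbidden cycle lengths}
Call a set $\Sigma$ of positive integers \emph{rich} if, for every integer $m\ge1$ and every $\varepsilon>0$, the set $\Sigma\cap[x,2^{x^\varepsilon}]$ contains a multiple of $m$ for all large $x$. The squares and the factorials are rich.

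\begin{restatable}{theorem}{ThmRich}\label{th:rich}
Let $\Sigma$ be rich. For every $p\ge2$ there is an integer $g_p$ such that every graph with girth at least $g_p$ and no cycle length in $\Sigma$ is $p$-path degenerate. If $\Sigma$ is the set of squares, the least such $g_p$ is $\Theta(p\log p)$.
\end{restatable}

When $\Sigma$ is the set of factorials, the class has super-exponential expansion, so it is not covered by \cite{LO}.

\subsection{Structure of the paper}

Section~\ref{sec:pre} collects our tools. Theorems~\ref{th:deg} and~\ref{th:pd} are proved in Section~\ref{sec:main}, and the applications in Section~\ref{sec:app}.

From \cite{LM} we take the plan of working in a sublinear expander, in the sense of Koml\'os and Szemer\'edi \cite{KS}, and of chaining gadgets that each offer two lengths. With degree $3$, our construction provides only boundedly many gadgets of the finest precision. We therefore use a shallow minor to control lengths up to a large modulus. We then reduce the modulus step by step, with gadgets at many scales. The last step needs only boundedly many gadgets, and the girth supplies them.

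\section{Preliminaries}\label{sec:pre}

For a vertex set $S$, let $N(S)$ be the set of vertices outside $S$ with a neighbor in $S$. An \emph{$S$--$T$ path} meets $S$ only in its first vertex and $T$ only in its last; it may be a single vertex. A \emph{model} of a graph $M$ is a family of disjoint connected vertex sets $(B_t)_{t\in V(M)}$, called \emph{branch sets}, with an edge between $B_t$ and $B_{t'}$ whenever $tt'\in E(M)$.

In a \emph{$w$-weighted} graph, each edge has a length in $\{1,\dots,w\}$, and the length of a path is the sum of the lengths of its edges. Girth always counts edges.

We use the following known results.

\begin{lemma}[{\cite[Lemma 3.1]{LO}}]\label{lem:LO}
A graph with girth at least $2p-1$ that is not $p$-path degenerate contains $G'(\ell)$ for some graph $G'$ with minimum degree at least $3$ and some lengths $\ell_e\le p-1$.
\end{lemma}

\begin{theorem}[\cite{AHL}]\label{th:AHL}
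A graph with average degree $\bar d\ge2$ and girth at least $g$ has at least $(\bar d-1)^{g/2-1}$ vertices.
\end{theorem}

The next theorem is due to Alon and Krivelevich \cite{AK}, and the linear bound to Das, Dragani\'c and Steiner. It is not needed for Theorems~\ref{th:deg} and~\ref{th:EG}.

\begin{theorem}[\cite{DDS}]\label{th:DDS}
Let $F$ be cubic and let $m\ge2$. Every graph with a complete minor of order $20m|F|$ contains some $F(\ell)$ with all the $\ell_e$ divisible by $m$.
\end{theorem}

Fix a set of \emph{sinks} in a digraph. A vertex set $X$ is \emph{linkable} if there are $|X|$ disjoint directed paths from $X$ to the sinks.

\begin{lemma}[{see \cite[Section 2.4]{Oxl}}]\label{lem:gammoid}
The linkable sets are the independent sets of a matroid.
\end{lemma}

We also need an elementary fact of Cauchy--Davenport type. The empty sum counts as a subset sum.

\begin{lemma}\label{lem:sums}
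Let $\mu\ge1$, and let $\delta_i,\tau_i$ be integers for $1\le i\le\mu$. There are signs $\varepsilon_i=\pm1$ and an index $j$ such that every multiple of $\gcd(\mu,2\tau_j)$ is congruent modulo $\mu$ to a subset sum of the numbers $\delta_i+\varepsilon_i\tau_i$.
\end{lemma}
\begin{proof}
In $\mathbb Z/\mu\mathbb Z$, let $A_0=\{0\}$ and $A_i=A_{i-1}\cup(A_{i-1}+\delta_i+\varepsilon_i\tau_i)$, choosing $\varepsilon_i$ so that $A_i\ne A_{i-1}$ if possible. The set cannot grow $\mu$ times. Hence some $A_{j-1}$ is invariant under adding $\delta_j+\tau_j$ and under adding $\delta_j-\tau_j$. It is then invariant under adding $2\tau_j$, and it contains $0$.
\end{proof}

\section{Subdivisions with prescribed lengths}\label{sec:main}

Both main theorems come from the following statement.

\begin{proposition}\label{prop:main}
There is an absolute constant $C_0$ with the following property. Let $d\ge3$, $w\ge1$ and $a\ge\max(C_0,d,w)$ be integers. Let $G$ be a $w$-weighted graph with minimum degree at least $d$ and girth $g\ge C_0(d+\log a)$. Then there are integers $q\in[1,w]$ and $n\ge2^{g/2-4}$ such that the following holds with $L=a\lceil\log n\rceil^4$.

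For every graph $\Gamma$ with $\Delta(\Gamma)\le d$ and $|\Gamma|,\|\Gamma\|\le a$, there are positive integers $(b_e)_{e\in E(\Gamma)}$ with sum at most $L^{102}$ such that $G$ contains a subdivision of $\Gamma$ with path lengths $b_e+x_e$, whenever each $x_e$ is either zero or a multiple of $2q$ in $[L^{102},n/L^{170}]$.
\end{proposition}

The proof occupies Sections~\ref{sec:H}--\ref{sec:switch}. There we fix $G,d,w,a$ and assume that $C_0$ is sufficiently large. The exponents are not optimized.

\subsection{A well-connected subgraph}\label{sec:H}

For $s\ge1$, let
\[
\phi(s)=\frac1{\log(8s)}\qquad\text{and}\qquad\rho(s)=\frac{s}{5\log^2(8s)}.
\]
The function $\phi$ is decreasing and $\rho$ is increasing. A vertex of a subgraph of $G$ is \emph{low} if its degree in that subgraph is less than $d$.

Let $H$ be a non-empty subgraph of $G$ with at most $|H|\phi(|H|)$ low vertices, and with $n=|H|$ minimum. It exists because $G$ has no low vertex.

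\begin{lemma}\label{lem:H}
We have $n\ge2^{g/2-4}$. Moreover, any two subsets of $V(H)$ of size at least $s$ are joined by at least $\rho(s)$ disjoint paths of $H$.
\end{lemma}
\begin{proof}
The average degree of $H$ is at least $3-3\phi(n)\ge2$. Since $\log(1-x)\ge-2x$ on $[0,1/2]$, we have
\[
\log(2-3\phi(n))\ge1-3\phi(n)=\frac{\log n}{\log(8n)}.
\]
Theorem~\ref{th:AHL} now gives $\log(8n)\ge g/2-1$.

For the second assertion, let $V(H)=A\cup B$, where $s\le|A|\le|B|$ and no edge joins $A\setminus B$ to $B\setminus A$. Put $t=|A|$ and $x=|A\cap B|$. By Menger's theorem, it suffices to show that $x\ge\rho(t)$.

We may assume $x<t/2$. Then $n\ge3t/2$, and $A$ and $B$ are proper subsets of $V(H)$. Together, $H[A]$ and $H[B]$ have at most $n\phi(n)+2x$ low vertices. By minimality,
\[
n\phi(n)+2x>t\phi(t)+|B|\phi(|B|)\ge t\phi(t)+(n-t)\phi(n).
\]
Therefore
\[
2x>t\bigl(\phi(t)-\phi(3t/2)\bigr)=\frac{t\log(3/2)}{\log(8t)\log(12t)}\ge2\rho(t).\qedhere
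\]
\end{proof}

From now on we work in $H$. Put $\lambda=5\log^2(8n)$. As $C_0$ is large, we have $n\ge L^{300}$ and $L\ge100\lambda\log n$. Applying Lemma~\ref{lem:H} to a set and its complement gives
\begin{equation}\label{eq:exp}
|N(S)|\ge\min(|S|,n-|S|)/\lambda\qquad\text{for all }S\subseteq V(H).
\end{equation}

\subsection{Short paths and shallow minors}

The paths in Lemma~\ref{lem:H} can be chosen to use few vertices.

\begin{lemma}\label{lem:short}
Let $S,Y\subseteq V(H)$ with $|S|=s\ge1$ and $|Y|\ge L^2s$. Then there are at least $\rho(s)$ disjoint $S$--$Y$ paths with at most $2L^2s^2$ vertices in total.
\end{lemma}
\begin{proof}
First let $A,B,W$ be vertex sets, with $A$ and $B$ non-empty and of size at least $3\lambda|W|$. By \eqref{eq:exp}, the balls around $A\setminus W$ in $H-W$ grow by a factor of at least $1+1/(2\lambda)$ per step, until they have more than $n/2$ vertices. The same holds for $B$. So $H-W$ has an $A$--$B$ path with at most $L$ vertices.

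Now let $r=\lceil\rho(s)\rceil\le s$, and take disjoint $S$--$Y$ paths $R_1,\dots,R_r$. We build a subgraph $K$. If $R_i$ has at most $L^2s$ vertices, put it in $K$. Otherwise, put in $K$ its initial segment $R_i'$ with $L^2s$ vertices, together with $r$ disjoint $V(R_i')$--$Y$ paths with at most $L$ vertices each. These can be found one at a time by the first paragraph, since $3\lambda rL\le L^2s$.

We have $|K|\le2L^2s^2$. A set of fewer than $r$ vertices misses some $R_i$. If this $R_i$ was shortened, the set also misses one of its $r$ added paths. So the set does not separate $S$ from $Y$ in $K$, and Menger's theorem applies in $K$.
\end{proof}

The next proof is the argument of Plotkin, Rao and Smith \cite{PRS}, in the form used by Krivelevich and Nenadov \cite[Theorem 8.1]{Kri}. We include it because we need the diameter bound.

\begin{lemma}\label{lem:minor}
Let $M$ be a graph without isolated vertices and with $\|M\|\le n/L^3$. Then $H$ has a model of $M$ in which any two vertices of a branch set are joined inside it by a path with at most $2L$ vertices.
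\end{lemma}
\begin{proof}
Consider the partitions of $V(H)$ into sets $D$, $U$ and $B_t$ ($t\in I$), where $I\subseteq V(M)$, such that:
\begin{itemize}
\item the sets $B_t$ form a model of $M[I]$ with the required diameter bound, and $|B_t|\le L\deg_M(t)$;
\item $|D|\le3n/4$ and $|N(D)\cap U|\le|D|/(6\lambda)$.
\end{itemize}
One example has $U=V(H)$. Choose a partition that maximizes $|D|$, and then $|I|$.

The union $W$ of the branch sets has at most $2n/L^2$ vertices. By \eqref{eq:exp}, $|D|/(3\lambda)\le|D|/(6\lambda)+|W|$. So $|D|\le6\lambda|W|\le n/4$, and $U\neq\emptyset$.

Every non-empty $S\subseteq U$ with $|S|\le|U|/2$ satisfies $|N(S)\cap U|>|S|/(6\lambda)$, as otherwise it could be moved to $D$. Hence any two vertices of $H[U]$ are joined in $H[U]$ by a path with at most $L$ vertices. Also, every $B_t$ has a neighbor in $U$, as otherwise it could be moved to $D$.

Suppose that some $t\in V(M)$ is not in $I$. Fix $u\in U$. For each neighbor $t'\in I$ of $t$, take a shortest path in $H[U]$ from $u$ to $N(B_{t'})$. These paths and $u$ form a valid branch set $B_t$, contrary to the choice of $I$.
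\end{proof}

Apply Lemma~\ref{lem:minor} to the complete join of a clique with $L^{70}$ vertices and a path with $\lfloor n/L^{75}\rfloor$ vertices, and fix the model. The branch sets of the clique are called \emph{hubs}, and those of the path are called \emph{links}.

\subsection{Combs and stars}

A \emph{comb} is a path with four distinct marked vertices, two of which are its ends. Its \emph{step} is the length of the subpath between the two inner marks. A \emph{star} is a copy of $K_{1,d}$ whose leaves are marked. The girth gives us combs whose step is the length of a single edge.

\begin{lemma}\label{lem:seeds}
The graph $H$ contains $a^7$ combs with four vertices each and $a$ stars, all disjoint. Moreover, there are disjoint connected sets $S_x$ of size $a^8$, one for each mark $x$, such that $S_x$ meets these combs and stars exactly in $x$.
\end{lemma}
\begin{proof}
Define the \emph{deficiency} of a graph as $\sum_v\max(0,3-\deg v)$. A $4$-reduction lowers the deficiency by at least one. It removes at most three vertices, and lowers the degrees of at most two others.

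Let $\beta=n\phi(n)$, so that $H$ has deficiency at most $3\beta$. Apply $4$-reductions to $H$ as long as possible, and call the result $H_1$. Then $|H_1|\ge n-9\beta$, and $H_1$ has at most $7\beta$ low vertices. Deleting them leaves at least $n-16\beta$ vertices and deficiency at most $7d\beta$. Apply $4$-reductions again as long as possible, and call the result $H_2$. Since $\log(8n)\ge g/2-1>16+21d$, the graph $H_2$ is non-empty. Each of its vertices has degree at least $d$ in $H_1$.

Fix a root in $H_2$, and consider the breadth-first tree of $H_1$ to depth $\lceil60\log a\rceil$. By the girth condition, all neighbors of a vertex above the last level, other than its parent, are its children. As no $4$-reduction applies to $H_1$, every vertex has a child, and has at least two descendants three levels below it, within this depth. The same holds for the subtree formed by the paths of $H_2$ starting at the root.

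Choose $a^7+a$ vertices of that subtree at depth $3\lceil8\log a\rceil$. From each, take a descending path $v_1v_2v_3v_4$ of $H_2$. Use $a^7$ of these paths as combs. For each other path, take the star with center $v_2$ whose leaves are $v_1$ and $d-1$ children of $v_2$.

Every mark $x$ has a child outside its comb or star. Take $x$, this child, and the descendants of this child in the next $3\lceil8\log a\rceil$ levels. These sets are connected and disjoint, and each has at least $a^8$ vertices. Trimming them gives the sets $S_x$.
\end{proof}

A \emph{port} is a vertex set that contains a hub, and in which any two vertices are joined by a path with at most $L^{70}$ vertices. Any two disjoint ports are joined by an edge. A subgraph with marked vertices is \emph{docked} if its marks have disjoint ports, each meeting the subgraph exactly in its own mark. Docked subgraphs are \emph{separate} if they are vertex-disjoint even when their ports are included.

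Let $a_j=a^{2^j}$, and let $J$ be the least index with $a_J\ge L^2$. Then $1\le J\le L$ and $a_J<L^4$. As $a$ is large,
\begin{equation}\label{eq:rho}
\rho(a_j^8)\ge100a_j^7\qquad\text{for all }j\ge0.
\end{equation}
The key lemma docks combs of all scales simultaneously.

\begin{lemma}\label{lem:dock}
There is a family of separate docked subgraphs of $H$ consisting of:
\begin{itemize}
\item $a$ stars;
\item $a^7$ combs of \emph{level} $0$, with four vertices each;
\item for $1\le j\le J$, a set of $a_j^7$ combs of \emph{level} $j$, with at most $a_j$ vertices each.
\end{itemize}
These subgraphs and their ports meet at most $L^{69}$ hubs and links.
\end{lemma}
\begin{proof}
Choose $L^{34}$ hubs, called \emph{relays}, and let $Y$ consist of one vertex from each.

Take the combs, stars and sets $S_x$ of Lemma~\ref{lem:seeds}. Let $X_0$ be the set of marks and $O$ the set of centers of the stars. Then $|X_0|\le5a^7$ and $|O|=a$. For each $x\in X_0$, Lemma~\ref{lem:short} and \eqref{eq:rho} give a family $\mathcal L_x$ of at least $100a^7$ disjoint $S_x$--$Y$ paths. Let $W_0$ consist of $O$, the sets $S_x$, and the vertices of all these paths.

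For $j=1,\dots,J$ in turn, choose $a_j^8$ hubs that are not relays and avoid $W_0\cup\dots\cup W_{j-1}$. Their union contains a path $P_j$ with $a_j^8$ vertices. Put $X_j=V(P_j)$. Lemma~\ref{lem:short} gives a family $\mathcal L_j$ of at least $100a_j^7$ disjoint $X_j$--$Y$ paths. Let $W_j$ consist of $X_j$ and the vertices of these paths. Every $W_j$, including $W_0$, has at most $3L^{66}$ vertices. So their union $W$ has at most $L^{68}$ vertices, and there are enough hubs at each stage.

Choose $L^{30}$ further hubs, called \emph{docks}, that are not relays and avoid $W$. For each relay and each dock, choose a path inside the relay, with at most $2L$ vertices, from its vertex in $Y$ to a neighbor of the dock. Let $W'$ consist of $W$ and the vertices of these paths. Then $|W'|+L^{30}\le L^{69}$.

Define a digraph as follows. Start with $H[W'\setminus O]$, with every edge directed both ways. Delete all arcs whose head is in $X_1\cup\dots\cup X_J$. For each dock add a sink, with an arc from every vertex that has a neighbor in that dock.

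\begin{claim}
The set $X_0$ is linkable. For $j\ge1$, the set $X_j$ has a linkable subset of size $20a_j^7$.
\end{claim}

We check Menger's condition. Let $Z$ be a set of fewer than $|X_0|$ vertices of the digraph. It misses some $S_x$ and some sink. At most $|Z\cup O|$ paths of $\mathcal L_x$ meet $Z\cup O$, and at most $|Z\cup O|$ end in a relay that meets $Z\cup O$. So some path does neither. We can walk from $x$ through $S_x$, along this path, and through its relay to the sink. This walk avoids $Z\cup O$. It also avoids $X_1,\dots,X_J$, which are disjoint from $W_0$ and from the relays. Thus $Z$ does not separate $X_0$ from the sinks.

Now let $j\ge1$ and $|Z|<20a_j^7$. Again $Z$ misses some sink. Discard the paths of $\mathcal L_j$ that meet $Z\cup O$, end in a relay meeting $Z\cup O$, or meet some $X_i$ with $1\le i<j$. Their number is at most
\[
2(20a_j^7+a)+\sum_{1\le i<j}a_i^8<100a_j^7.
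\]
A remaining path meets $X_j$ only in its first vertex, and avoids each $X_i$ with $i>j$ by construction. So it extends through its relay to the sink, avoiding $Z$. This proves the claim.

\medskip
Starting with $X_0$, add $8a_j^7$ vertices of $X_j$ for $j=1,\dots,J$ in turn, keeping the set linkable. This is possible by the claim and Lemma~\ref{lem:gammoid}, since before stage $j$ the set has at most $\sum_{i<j}8a_i^7\le a_j^7$ elements.

Take disjoint paths from the final set to the sinks. Each meets $X_0\cup\dots\cup X_J$ only in its first vertex: no arc has its head in $X_j$ for $j\ge1$, and every vertex of $X_0$ starts its own path. Replacing each sink by its dock turns these paths into disjoint ports.

Finally, for $j\ge1$, split the chosen vertices of $P_j$ into $2a_j^7$ consecutive quadruples. They are the marks of disjoint combs. As $|P_j|=a_j^8$, at least $a_j^7$ of these combs have at most $a_j$ vertices.
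\end{proof}

Fix this family. Let $q\in[1,w]$ be a step shared by at least $a^6$ combs of level $0$. Hubs and links that avoid the family and its ports are \emph{free}. There are at least $L^{69}$ free hubs, and at least $n/L^{145}$ consecutive free links.

\subsection{Switches}\label{sec:switch}

A \emph{switch} is an ordered pair of paths with the same two ends, which are its marks. The two paths may share other vertices. The \emph{span} of the switch is the length of the second path minus the length of the first, and may be negative. We use two constructions.

\subsubsection*{Comb switches}
Consider a comb of our family, with marks $x,u,v,y$ in this order and step $\tau$. Take two free hubs $B,B'$ and a vertex $z\in B'$ with a neighbor in $B$. Let $R_u$ be a shortest path from $z$ through $B$ and the port of $u$ to $u$, where we count vertices. Define $R_v$ in the same way. Let $\delta$ be the length of $R_u$ minus that of $R_v$.

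Extending $R_v$ and $R_u$ along the comb to $y$ gives a switch with span $\delta+\tau$. Extending them to $x$ gives a switch with span $\delta-\tau$. We may use either one. It is docked, with ports $B'$ and the port of $y$ or $x$. Both its paths have length at most $L^{72}$.

\subsubsection*{Link switches}
Let $t\ge2L^3$. Take four free hubs $B_1,\dots,B_4$ and $t$ consecutive free links. Let $x\in B_1$ have a neighbor in $B_2$, and let $y\in B_4$ have a neighbor in $B_3$. The first path goes from $x$ through $B_2$ and $B_3$ to $y$. The second goes from $x$ through $B_2$, the $t$ links and $B_3$ to $y$. Each uses at most $2L$ vertices per branch set.

This switch is docked, with ports $B_1$ and $B_4$. Its first path has length at most $L^3$, and its span lies in $[t/2,L^3t]$. We call $t$ its \emph{scale}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $t_i=2^{i+1}L^3$, and let $I$ be the largest index with $t_I\le n/L^{165}$. To each edge $e$ of $\Gamma$, allot its own supply of:
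\begin{itemize}
\item $L^{18}$ link switches of scale $t_i$, for each $0\le i\le I$;
\item $a_j^5$ combs of level $j$, for each $0\le j\le J$, those of level $0$ having step $q$.
\end{itemize}
In total there are at most $L^{19}$ link switches and $L^{29}$ combs. The resulting switches need at most $L^{30}$ free hubs and $L^{19}t_I\le n/L^{145}$ free links. So they can be made separate from each other and from the stars.

Fix an edge $e$. The next two claims concern its supply.

\begin{claim}\label{cl:coarse}
There is a positive integer $\mu\le L^7$ such that every multiple of $\mu$ in $[0,t_I]$ is a subset sum of the spans of the link switches.
\end{claim}

The spans at scale $t_0$ lie in $[t_0/2,L^7]$, so $L^{11}$ of them have a common value $\mu$. For $i\ge1$, split the spans at scale $t_i$ into $L^{11}$ groups of size $L^7\ge\mu$. Each group has a non-empty subset whose sum is divisible by $\mu$, and this sum lies in $[t_i/2,L^{10}t_i]$.

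We now have $L^{11}$ multiples of $\mu$ at each scale. List them by increasing scale. Those at scale $t_0$ equal $\mu$. Each later one is at most the sum of its predecessors, because $L^{11}t_{i-1}/2\ge L^{10}t_i$. By induction, the subset sums of the list include all multiples of $\mu$ up to its total, which exceeds $t_I$. This proves the claim.

\begin{claim}\label{cl:fine}
One can choose a switch for each comb so that every multiple of $2q$ is congruent modulo $\mu$ to a subset sum of their spans.
\end{claim}

Put $\mu_{J+1}=\mu$, so that $\mu_{J+1}\le a_J^5$. For $j=J,\dots,0$, apply Lemma~\ref{lem:sums} with modulus $\mu_{j+1}$ to the pairs $(\delta,\tau)$ of the combs of level $j$. This chooses their switches and gives a number $\mu_j=\gcd(\mu_{j+1},2\tau)$, where $\tau$ is the step of one of them. Every multiple of $\mu_j$ is then a subset sum of spans of level $j$ plus a multiple of $\mu_{j+1}$.

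If $j\ge1$, then
\[
\mu_j\le2\tau\le2a\,a_j=2a\,a_{j-1}^2\le a_{j-1}^5,
\]
so there are enough combs for the next application. At the end, $\mu_0$ divides $2q$. Using the levels in the order $0,1,\dots,J$ proves the claim.

\medskip
Let $x$ be a multiple of $2q$ in $[L^{102},n/L^{170}]$. By Claim~\ref{cl:fine}, some subset sum $\sigma$ of the spans of the comb switches satisfies $\sigma\equiv x\pmod\mu$. Since $|\sigma|\le L^{101}$, we have $0\le x-\sigma\le t_I$. By Claim~\ref{cl:coarse}, $x$ is a subset sum of the spans of the switches of $e$.

It remains to assemble the subdivision. Give each vertex of $\Gamma$ a star, and assign distinct leaves to its incident edges. For an edge $e=uv$, arrange in a row the leaf assigned to it at $u$, the switches of $e$, and the leaf assigned to it at $v$. Join consecutive members through the two corresponding ports, by a path with at most $2L^{70}$ vertices. Each port is used at most once.

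Any choice of one path in each switch now gives a subdivision of $\Gamma$, whose branch vertices are the centers of the stars. Let $b_e$ be the length obtained for $e$ when all first paths are chosen. There are at most $2L^{29}$ switches, so $\sum_e b_e\le L^{102}$. Changing to second paths adds to $b_e$ any subset sum of the spans of $e$, independently for different edges.
\end{proof}

\subsection{Proofs of the main theorems}

It remains to choose $\Gamma$ so that the unknown residues of the $b_e$ cause no harm. In the setting of Proposition~\ref{prop:main}, we have the following.

\begin{lemma}\label{lem:finish}
Suppose that $\Gamma$ contains a subdivision of $F$ in which the sum of the $b_e$ along each path is divisible by $2q$. Then $G$ contains a subdivision of $F$ with any prescribed path lengths that are multiples of $2q$ in $[2L^{102},n/L^{170}]$.
\end{lemma}
\begin{proof}
On one edge $e$ of each path, let $x_e$ be the prescribed length minus the sum along that path. Let $x_e=0$ elsewhere.
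\end{proof}

\ThmDeg*
\begin{proof}
We may assume that $F$ has an edge. Let $d=\max(3,\Delta(F))$, and obtain $F'$ by subdividing each edge of $F$ once. Since $F'$ is bipartite, it has a proper edge coloring $\chi$ with colors $1,\dots,d$.

Construct $\Gamma$ from a set $V$ of $|F'|2^{\|F'\|}$ vertices. For each $v\in V$ and each color $i$, add a path $A_{v,i}$ with $\|F'\|$ vertices and join one of its ends to $v$. For each $f\in E(F')$, add a path $B_f$ with $|V|$ vertices. For all $v$ and $f$, add an edge between $A_{v,\chi(f)}$ and $B_f$, in such a way that these edges form a matching. Then $\Delta(\Gamma)\le d$.

Apply Proposition~\ref{prop:main} with $w=1$, so that $q=1$, and with $a$ depending only on $F$. For $v\in V$ and $f\in E(F')$, consider the path from $v$ through $A_{v,\chi(f)}$ and $B_f$ to the first vertex of $B_f$. Let $\pi_f(v)$ be the parity of the sum of the $b_e$ along it. Some $|F'|$ vertices of $V$ have the same vector $(\pi_f(v))_f$. Identify them with the vertices of $F'$.

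For each edge $f=uv$ of $F'$, join $u$ to $v$ through $A_{u,\chi(f)}$, $B_f$ and $A_{v,\chi(f)}$. The sum along this path has parity $\pi_f(u)+\pi_f(v)=0$. The paths are internally disjoint because $\chi$ is proper. So Lemma~\ref{lem:finish} applies to $F$. If $g_F$ is large, then $L\le\log^5n$, and we may take $c=900$.
\end{proof}

\ThmPD*
\begin{proof}
Take $G'$ from Lemma~\ref{lem:LO}, and regard it as a $(p-1)$-weighted graph. Its girth is at least $g/(p-1)$.

Let $h=320pk$. Replacing each vertex of $K_h$ by a path gives a graph $\Gamma$ with maximum degree $3$, a $K_h$ minor, and at most $2h^2$ vertices and at most $2h^2$ edges. If $C$ is large, Proposition~\ref{prop:main} applies to $G'$ and $\Gamma$, with $d=3$ and $a=\max(\lceil C_0\rceil,2h^2)$. It gives $q$, $n$ and $b=(b_e)$.

The graph $F$ is contained in a cubic graph $F^+$ with at most $8k$ vertices. To see this, take two copies, join each vertex of degree less than $3$ to its twin, and do so three times in all. By Theorem~\ref{th:DDS}, $\Gamma(b)$ contains a subdivision of $F^+$ whose path lengths are divisible by $2q$. Its branch vertices have degree $3$, so they are vertices of $\Gamma$. Hence Lemma~\ref{lem:finish} applies to $F$.

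Finally, choose $c$ so that $\Lambda\ge L^{170}$, and then $C$ so large that $n\ge\Lambda^3$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Powers of two}

\ThmEG*
\begin{proof}
Apply Theorem~\ref{th:deg} to a triangle. We obtain cycles of all even lengths between $3\log^{900}n+6$ and $n/\log^{900}n$. If $g_0$ is large, this interval contains $[\log^{901}n,\ n/\log^{901}n]$, and the latter contains a power of two.
\end{proof}

\subsection{Classes with forbidden cycle lengths}

\ThmRich*
\begin{proof}
Let $G$ have girth $g\ge Cp\log(3p)$ and not be $p$-path degenerate. Apply Theorem~\ref{th:pd} with $k=3$ to a triangle. As $2q\le\Lambda$, the graph $G$ has cycles of all lengths divisible by $2q$ in $[6\Lambda,n/\Lambda]$.

Fix $p$ and put $x=6\Lambda$. If $g$ is large, then $x$ is large and $x\le\log^{c+1}n$. For $\varepsilon=1/(2c+2)$, we get
\[
2^{x^\varepsilon}\le2^{\sqrt{\log n}}\le n/\Lambda.
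\]
Since $\Sigma$ is rich and $q<p$, some cycle length of $G$ belongs to $\Sigma$ once $g$ is large enough.

For squares, the assumption $g\ge Cp\log(3p)$ already suffices. Indeed, $\Lambda\ge\max(24,4q^2)$. So the least number of the form $(2qj)^2$ that is at least $6\Lambda$ is at most $24\Lambda\le n/\Lambda$.

For the lower bound, let $p$ be large and choose a prime $r$ with $p/3\le r<p$. There is a cubic graph with fewer than $r$ vertices and girth $\Omega(\log r)$ \cite{ES}. Replace each edge by a path with $r$ edges. The result has girth $\Omega(p\log p)$ and admits no $p$-reduction. Its cycle lengths are divisible by $r$ but not by $r^2$, so none is a square.
\end{proof}

Some divisibility condition on $\Sigma$ is necessary. If $\Sigma$ contains only finitely many multiples of $m$, replace each edge of a cubic graph of large girth by a path with $m$ edges. The result has no cycle length in $\Sigma$ and is not $(m+1)$-path degenerate.

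Lastly, consider the class of graphs with no cycle of factorial length. For a prime $r\ge5$, let $h=(r-1)!-1$, and replace each edge of $K_h$ by a path with $r$ edges. All cycle lengths are multiples of $r$ smaller than $r!$, so this graph belongs to the class. It has $K_h$ as a minor at depth at most $r$. The class therefore has super-exponential expansion. Nevertheless, by Theorem~\ref{th:rich}, the coloring bounds for path degenerate graphs in \cite[Section 4]{LO} apply to its members of large girth.

\end{document}
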